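\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times}
\usepackage{microtype,enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks,bookmarksnumbered]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pois}{\operatorname{Po}}
\newcommand{\wild}{\operatorname{wild}}
\newcommand{\PHI}{\boldsymbol{\Phi}}
\newcommand{\rsat}{r_{\mathrm{sat}}}
\newcommand{\zz}{\mathfrak z}
\newcommand{\Lfun}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sw}{\mathsf w}
\newcommand{\av}[1]{\langle #1\rangle}
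\title{Survey propagation counts the clusters\\ of random $k$-SAT for large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that for large $k$, at every density between $(1+o_k(1))2^k\ln k/k$ and the satisfiability threshold, a random $k$-SAT formula on $N$ variables has $\exp(N\Sigma+o(N))$ clusters of solutions, where $\Sigma$ is the complexity predicted by Survey Propagation. In the same range, we show that any fixed number of variables are frozen to true, frozen to false or free asymptotically independently in a uniformly random cluster, with the probabilities that Survey Propagation computes.
\end{abstract}

\section{Introduction}\label{sec:introduction}

The random formula $\PHI_k(N,r)$ has $N$ Boolean variables and a Poisson number of clauses with mean $rN$. Each clause is an independent uniform choice among the disjunctions of $k$ literals on distinct variables. The parameter $r$ is the \emph{density}, $\rsat=\rsat(k)$ is the satisfiability threshold, and w.h.p.\ means with probability $1-o(1)$ as $N\to\infty$. A \emph{cluster} is a connected component of the set of solutions, where solutions at Hamming distance one are adjacent. A variable is \emph{frozen} in a cluster if it takes only one value there, and \emph{free} otherwise. The \emph{projection} of the cluster is the vector in $\{0,1,*\}^N$ that lists the frozen values and has $*$ at the free variables.

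In 2002, M\'ezard, Parisi and Zecchina~\cite{MPZ} introduced Survey Propagation (SP) as a method for computing with the uniform distribution on clusters; see also~\cite{BMZ,MMZ}. They made three predictions. The output of SP at a variable is the distribution of its projection in a random cluster. The number of clusters is $\exp(N\Sigma+o(N))$, where the \emph{complexity} $\Sigma$ is an explicit functional of the SP fixed point. Consequently, $\rsat$ is the density at which $\Sigma$ vanishes.

The third prediction is now a theorem. Ding, Sly and Sun (DSS)~\cite{DSS} proved it for large $k$, and Achlioptas and Vorobyev~\cite{AV1,AV2} recently proved it for every $k\ge3$. These theorems do not establish the first two predictions. In particular, the proof for all $k$ requires no correspondence between SP messages and clusters~\cite[\S1.7]{AV2}.

The rigorous study of clusters began with M\'ezard, Mora and Zecchina~\cite{MMoZ} and Achlioptas and Ricci-Tersenghi~\cite{ART}. The latter authors proved that at suitable densities there are exponentially many clusters when $k\ge8$, and that every cluster has frozen variables when $k\ge9$. They singled out as an open problem the other assumption behind SP, namely that the distribution of cluster projections factorizes over distant variables~\cite[\S4]{ART}. Achlioptas and Coja-Oghlan~\cite{ACO} showed that most solutions lie in small, well separated groups once the density exceeds $(1+o_k(1))2^k\ln k/k$. Estimates for the number of clusters of given sizes appear in the recent preprint~\cite[\S C.3]{CC}. For random \emph{regular} NAE-SAT, where all local neighborhoods look alike, clusters have been counted sharply by moment methods~\cite{SSZ,NSS}. To our knowledge, neither of the first two predictions had been proved for random $k$-SAT at any density with $\Sigma>0$.

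\subsection{Our contribution}

We prove both predictions for all sufficiently large $k$. Fix $\varepsilon>0$, let $k\ge k_0(\varepsilon)$, and let
\begin{equation}\label{eq:range}
 (1+\varepsilon)\frac{2^k\ln k}{k}\le r<\rsat .
\end{equation}
To leading order, this is the whole satisfiable range in which SP is predicted to have a nontrivial fixed point~\cite{MMZ}.

\paragraph{SP counts the clusters (Theorem~\ref{thm:count}, informal).}
W.h.p.\ there are $\exp(N\Sigma(r)+o(N))$ clusters. The count is the same if solutions are declared adjacent at any distance up to a small constant times $N/k$.

\paragraph{SP computes the cluster marginals (Theorem~\ref{thm:marginals}, informal).}
In a uniformly random cluster, the projections of any fixed number of variables are asymptotically independent. Running SP on the formula for $t$ rounds gives their distributions with expected error $O(2^{-t})$.\bigskip

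The second theorem answers the question of~\cite{ART} in the range~\eqref{eq:range}, for all but a vanishing fraction of the pairs of variables. We do not treat small $k$. For $k=3$ the prediction is expected to fail in part of the clustered phase~\cite{MPR}.

We grow the formula one variable at a time, as in the cavity scheme of Aizenman, Sims and Starr~\cite{ASS}, but keep the rate of each clause fixed, so that the density increases. A contraction estimate shows that at each step the number of well separated groups of solutions changes by the factor that SP predicts. Since these groups die out at $\rsat$, summing the logarithms of the factors gives their number at every earlier time. Contraction of cavity equations goes back to Talagrand's work at high temperature~\cite{Tal}. We combine it with the pinning lemma~\cite{Mon,RT,CKPZ} and with first moment estimates of the kind used in~\cite{MMoZ,ART,ACO}. The idea of bounding the number of clusters from below through satisfiability at a larger density also appears in~\cite[\S C.3]{CC}.

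Section~\ref{sec:sp} states the results and introduces the groups of solutions, which we call blocks. Section~\ref{sec:abstract} proves the contraction estimate in an abstract setting, and Section~\ref{sec:step} applies it to formulas. Section~\ref{sec:blocks} counts blocks, and Section~\ref{sec:clusters} passes from blocks to clusters.

\section{Survey Propagation and the reduction to blocks}\label{sec:sp}

\subsection{The recursion on the formula and on the tree}

Put $m=k-1$, $\Lfun(p)=-\ln(1-p)$ and, for $U,\overline U\in[0,1]$,
\[
 \zz(U,\overline U)=U+\overline U-U\overline U,\qquad
 \varphi(U,\overline U)=\frac{U(1-\overline U)}{\zz(U,\overline U)},\qquad \varphi(0,0)=0 .
\]
On a formula, SP keeps a number $\pi^{(t)}_l$ for each literal $l$ and a number $\pi^{(t)}_{l\to a}$ for each clause $a\ni l$. All of them equal $1/2$ when $t=0$. One round sets
\[
 U_l=\prod_{a\ni l}\Big(1-\prod_{l'\in a\setminus\{l\}}\pi^{(t)}_{l'\to a}\Big),
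 \qquad \pi_l^{(t+1)}=\varphi(U_l,U_{\neg l}),
\]
and defines $\pi^{(t+1)}_{l\to a}$ in the same way with the factor of $a$ left out. The number $\pi^{(t)}_l$ estimates the probability that $l$ is frozen to false. Accordingly, for a variable $v$, let $\mathsf P^{(t)}_v$ be the distribution on $\{0,1,*\}$ with mass $\pi^{(t)}_v$ at $0$ and mass $\pi^{(t)}_{\neg v}$ at $1$.

On the limiting Poisson tree, a round becomes a map $T_r$ on probability laws on $[0,1)$. Given a law $x$, let $U,\overline U$ be independent products of $\Pois(kr/2)$ independent factors $1-X_1\cdots X_m$, with the $X_i$ independent of law $x$. Then $T_rx$ is the law of $\varphi(U,\overline U)$. The complexity of $x$ is
\begin{equation}\label{eq:complexity}
 \Sigma_r(x)=\E\ln\zz(U,\overline U)+(k-1)r\,\E\Lfun(X_1\cdots X_k).
\end{equation}

Throughout, $\varepsilon>0$ is fixed, $\eta>0$ is sufficiently small in terms of $\varepsilon$, and $k$ is sufficiently large in terms of both. We put
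\[
 \delta=\eta/k,\qquad I_k=\big[(1+\varepsilon/2)2^k\ln k/k,\ 2^k\ln2\big].
\]
The letter $C$ denotes absolute constants, and $C_k$ denotes constants depending on $k,\varepsilon,\eta$.

\subsection{The main results}

\begin{proposition}[The SP limit]\label{prop:sp}
For every $r\in I_k$, the laws $T_r^t\delta_{1/2}$ converge weakly to a fixed point $x_r$, where $\delta_{1/2}$ is the point mass at $1/2$. The function $\Sigma(r)=\Sigma_r(x_r)$ is continuously differentiable, and $\Sigma'(r)=-\E\Lfun(X_1\cdots X_k)<0$ with the $X_i$ independent of law $x_r$.
\end{proposition}

An \emph{$\ell$-cluster} is a component of the set of solutions when solutions at distance at most $\ell$ are adjacent. Let $\mathcal N_\ell$ be the number of $\ell$-clusters. In both theorems, $r$ satisfies~\eqref{eq:range} and $\ell=\ell(N)$ is any sequence of integers with $1\le\ell\le\delta N$.

\begin{theorem}[The number of clusters]\label{thm:count}
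For $\PHI_k(N,r)$, we have $N^{-1}\ln\mathcal N_\ell\to\Sigma(r)$ in probability. The same holds for a formula with exactly $\lfloor rN\rfloor$ uniformly random clauses.
\end{theorem}

\begin{theorem}[The cluster marginals]\label{thm:marginals}
Let $\mathsf Q_j$ be the joint law of the first $j$ coordinates of the projection of a uniformly random $\ell$-cluster of $\PHI_k(N,r)$, defined arbitrarily if the formula is unsatisfiable. For all $j\ge1$ and $t\ge0$,
\[
 \limsup_{N\to\infty}\ \E\, d_{\mathrm{TV}}\big(\mathsf Q_j,\ \mathsf P_1^{(t)}\otimes\cdots\otimes\mathsf P_j^{(t)}\big)\le j\,2^{1-t}.
\]
\end{theorem}

We use the following known results, the first of them for large $k$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The threshold satisfies $2^k\ln2-2<\rsat<2^k\ln2$. Formulas of density $r<\rsat$ are satisfiable w.h.p., and at $r=\rsat$ the limit of $T_r^t\delta_{1/2}$ has zero complexity \cite[Theorem~1]{DSS}, \cite[Theorem~2]{AV1}.
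\item\label{F2} For $r>\rsat$ there is $c>0$ such that w.h.p.\ no assignment violates fewer than $cN$ clauses \cite[Corollary~5]{AV1}.
\item\label{F3} If $\int\Lfun\,dx<\infty$ and $T_rx\ne x$, then $\Sigma_r(T_rx)<\Sigma_r(x)$. This is the score ascent lemma of Achlioptas and Vorobyev~\cite[\S3.2]{AV1}. Moreover, by~\cite[\S2.3]{AV1}, whenever $\int\Lfun\,dx<\infty$,
\[
 \partial_r\Sigma_r(x)=(k-1)\E\Lfun(X_1\cdots X_k)-k\,\E\Lfun(X_1\cdots X_mX'),
\]
with independent $X_i\sim x$ and $X'\sim T_rx$.
\end{enumerate}
By \ref{F1} and Proposition~\ref{prop:sp}, $\Sigma(\rsat)=0$ and $\Sigma(r)>0$ for $r<\rsat$.

\subsection{The reduction to blocks}\label{sec:reduction}

Fix $r$ as in~\eqref{eq:range} and put $\rho=\lfloor\delta N\rfloor$ and $\mathfrak p=rN/(2^k\binom Nk)$. Give every clause on the variables $1,2,\ldots$ an independent $\Pois(\mathfrak p)$ multiplicity, and let $\Phi_n$ be the formula induced on the first $n$ variables. Then $\Phi_N$ is distributed as $\PHI_k(N,r)$. The density $r_n$ of $\Phi_n$ and its expected number of solutions $Q_n$ satisfy
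\[
 \lambda_n:=k2^{-k}r_n=\mathfrak p\binom{n-1}{k-1},\qquad
 Q_n=2^n\exp\Big(-\mathfrak p\binom nk\Big).
\]
We consider only $n$ with $r_n\in I_k$. For these, $N/2\le n\le2N$, and $Q_n\ge1$ decreases with $n$. If $n/N\to s$, then $r_n\to r(s):=rs^{k-1}$. We call $s$ a \emph{time} if $r(s)$ is in the interior of $I_k$, and a \emph{subcritical} time if also $r(s)<\rsat$.

A \emph{block} of a formula is a nonempty set of solutions that has at most $\rho$ free variables and lies at distance more than $\rho$ from all other solutions. Thus a block is a $\rho$-cluster, and it contains every solution that agrees with its frozen values. Let $Z_n$ be the number of blocks of $\Phi_n$.

The \emph{residual graph} of a block $\gamma$ is the incidence graph between its free variables and the clauses with no literal frozen to true. The block is the product of the solution sets of the components of this graph. Let $\beta(\gamma)$ be the cyclomatic number of the graph, that is, edges minus vertices plus components.

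\begin{lemma}[Clusters inside a block]\label{lem:forest}
A satisfiable formula with an acyclic incidence graph has exactly one cluster. A block $\gamma$ contains at most $\min\{2^{\beta(\gamma)},2^\rho\}$ clusters.
\end{lemma}
\begin{proof}
Let two solutions $\sigma,\sigma'$ differ on a set $V\ne\emptyset$, and suppose that no variable of $V$ can be flipped in $\sigma$. Then each $v\in V$ supplies the only true literal of a clause $a_v$. These clauses are distinct, and each contains a second variable of $V$ because $\sigma'$ satisfies it. This gives a subgraph with $2|V|$ vertices and at least $2|V|$ edges, and hence a cycle. In the acyclic case we can therefore move $\sigma$ to $\sigma'$ one flip at a time. For the second claim, delete at most $\beta(\gamma)$ variables to destroy all cycles and apply the first claim to each of their assignments.
\end{proof}

For the upper bound on $Z_n$ we allow variables to be deleted at a price. Let $\Phi_n-E$ be the formula obtained by removing the variables in $E$ and all clauses containing them. A \emph{configuration} is a pair $(E,\sigma)$ with $\sigma$ a solution of $\Phi_n-E$. Its weight is $\zeta^{|E|}$, where $\zeta\ge0$ is a constant sufficiently small in terms of $k$. When $\zeta=0$ we allow only $E=\emptyset$. To measure distances we extend $\sigma$ by zero on $E$.

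A set $V$ of undeleted variables is \emph{closed} if every clause of $\Phi_n-E$ whose only true literal is on a variable of $V$ contains a second variable of $V$. A configuration is \emph{good} if $|E|\le\rho/4$ and no closed set has size in $(\rho/2,2\rho]$. Otherwise it is \emph{bad}. Let $B_n$ be the total weight of the bad configurations.

The \emph{extension} to $n'\ge n$ of a block of $\Phi_n-E$ is the set of solutions of $\Phi_{n'}-E$ whose restrictions lie in it.

\begin{lemma}[Extensions]\label{lem:extension}
If $(E,\sigma)$ is good, then $\sigma$ lies in a block of $\Phi_n-E$ with at most $\rho/2$ free variables. The extension of this block to any $n'\le n+\rho/2$ is empty or a block. Given $\Phi_n$, the extension of any block of $\Phi_n$ to $n+j$ is nonempty with probability at most $(2/3)^j$.
\end{lemma}
\begin{proof}
Unions of closed sets are closed. By induction, the union $V$ of all closed sets of size at most $2\rho$ has size at most $\rho/2$. The set on which $\sigma$ differs from another solution is closed. Hence the solutions within distance $2\rho$ of $\sigma$ agree with $\sigma$ outside $V$, and they form a block. An extension gains at most $n'-n$ free variables and keeps its distance from the other solutions.

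For the last claim, consider a literal on a later variable. The number of clauses consisting of this literal and $m$ literals frozen to false in the block is Poisson with mean at least one. If both literals of a later variable have such a clause, the extension is empty. This happens independently for each of the $j$ variables, with probability at least $(1-e^{-1})^2>1/3$.
\end{proof}

\begin{lemma}[First moment estimates]\label{lem:geometry}
W.h.p.\ the following hold for all $n$ simultaneously. The first two fail with exponentially small probability.
\begin{enumerate}[label=(\roman*)]
\item $B_n\le e^{-20\rho}Q_n$.
\item The pairs of configurations at distance in $(\rho/2,(1/2-\eta)n)$ have total weight at most $e^{-20\rho}Q_n^2$.
\item $\max\{Z_n,1\}\ge e^{-3\rho}Q_n$. In particular, $B_n\le e^{-17\rho}\max\{Z_n,1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Configurations with $|E|>\rho/4$ have total weight at most $3^n\zeta^{\rho/4}\le e^{-22\rho}$. Fix a smaller $E$, an assignment $\sigma$, and a set $V$ of size $y\in(\rho/2,2\rho]$. The probability that $\sigma$ satisfies $\Phi_n-E$ is at most $2^{-n}Q_ne^{\lambda_n|E|}$. Independently, $V$ is closed with probability
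\[
 \exp\Big(-y\,\mathfrak p\binom{n-y-|E|}{k-1}\Big)\le e^{-y\lambda_n(1-6\eta)}.
\]
There are at most $(en/y)^y\le(11k/\eta)^y$ choices of $V$. Since $\lambda_n\ge(1+\varepsilon/2)\ln k$, we have $\lambda_n(1-6\eta)-\ln(11k/\eta)\ge50$. The sum over $E$ contributes a factor $(1+\zeta e^{\lambda_n})^n\le e^\rho$. Thus $\E B_n\le e^{-21\rho}Q_n$, and Markov's inequality applies.

(ii) Two assignments at distance $yn$ together violate $2\binom nk-\binom{(1-y)n}k$ possible clauses. Since $\mathfrak p\binom nk\le n\ln2$, the expected weight of the pairs at this distance is at most
\[
 Q_n^2\,(1+\zeta e^{2\lambda_n})^{2n}\exp\big(-n\big[(1-(1-y)^k)\ln2-\mathrm H(y)\big]\big),
\]
where $\mathrm H$ is the binary entropy in nats. For $\delta/5\le y\le k^{-1/2}$ the bracket is at least $(1-e^{-\eta/5})\ln2-o_k(1)$. For $k^{-1/2}\le y\le1/2-\eta$ it is at least $2\eta^2-o_k(1)$. Both bounds exceed $50\delta$, so Markov's inequality applies again.

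(iii) Let $\mathcal S_n$ be the set of solutions of $\Phi_n$. Then $|\mathcal S_n|/Q_n$ is a martingale in $n$. Let $n_*$ be the last $n$ with $r_n\le2^k\ln2-2$, so that $Q_{n_*}\le e^{\rho/2}$. The claim is trivial for $n>n_*$. Stop at the first $n\le n_*$ with $|\mathcal S_n|<e^{-\rho}Q_n$. The probability that such an $n$ exists and $\mathcal S_{n_*}\ne\emptyset$ is at most $e^{-\rho}Q_{n_*}=o(1)$. By~\ref{F1}, w.h.p.\ no such $n$ exists. By (i), at least half of the solutions then lie in blocks, and each block has at most $2^\rho$ elements.
\end{proof}

We also use the standard fact that w.h.p.\ the squared degrees of the variables sum to at most $C_kN$. By Cauchy--Schwarz, this implies that
\begin{equation}\label{eq:degrees}
 \text{every set $V$ of variables has total degree at most }C_k\sqrt{|V|N}.
\end{equation}

\section{The abstract one-step argument}\label{sec:abstract}

We do not know in advance that the distribution of a random block is close to a product. Pinning gives only a mixture of products, and adding a variable changes the weights of the mixture. This section shows that the SP update contracts in spite of that reweighting.

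\subsection{Mixtures of product laws}\label{sec:mixtures}

Fix a density $r\in I_k$ and put $\lambda=kr2^{-k}$ and $d=kr/2=\lambda2^m$. Thus $(1+\varepsilon/2)\ln k\le\lambda\le k\ln2$. Consider a probability space of \emph{literals} $v$ with a reference function $\pi(v)\in[0,1)$. Consider also a finite probability space of \emph{cells} $u$, with average $\av\cdot$. Each cell carries nonnegative functions $f_u,y_u,w_u$ of the literal, with $w_u\le y_u\le1-f_u$. They will be the probabilities that the literal is frozen to false, is free, and is free in a large or cyclic residual component. We assume, for all $u$ and for $g\in\{\pi,f_u\}$, that
\begin{equation}\label{eq:H}
 |\E g-\tfrac12|\le3\delta,\qquad \E(g-\tfrac12)^2\le2\eta,\qquad
 \E y_u\le3\delta,\qquad \E(1-\pi)^{-3}\le11 .
\end{equation}
Put $D_u=\E(f_u-\pi)^2$, $\omega_u=\E w_u$, $D=\av{D_u}$ and $\omega=\av{\omega_u}$.

A \emph{clause} is a tuple $a=(v_1,\ldots,v_m)$ of independent literals. With products taken over its entries, let
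\[
 p_\pi=\prod\pi,\quad p_u=\prod f_u,\quad q_u=\prod(f_u+w_u),\quad
 g_u=\prod(f_u+y_u+3w_u)-\prod(f_u+y_u).
\]
Let $\cA,\overline\cA$ be independent collections of $\Pois(d)$ independent clauses. Let $U_\pi,U_u,\widehat U_u$ be the products over $\cA$ of $1-p_\pi$, $1-p_u$ and $1-q_u$. A bar denotes the same product over $\overline\cA$. Define
\begin{gather*}
 \zz_u=\zz(U_u,\overline U_u),\qquad
 X_u=\big(\varphi(U_u,\overline U_u)-\varphi(U_\pi,\overline U_\pi)\big)^2,\qquad
 \Lambda=\max\big\{\av{\widehat U_u},\av{\overline{\widehat U}_u}\big\},\\
 \Theta_u=\prod_{\cA\cup\overline\cA}(1+g_u)-1,\qquad
 \Theta^*_u=\prod_{\cA\cup\overline\cA}(1-p_u+g_u)-U_u\overline U_u .
\end{gather*}

\begin{proposition}[One step]\label{prop:onestep}
Under~\eqref{eq:H}, $\E X_u\le D_u/8$ and $\E\Theta_u\le3^k\omega_u$. Moreover, there is an event $\cB$ with $\Prb(\cB)\le50^{-k}(D+\omega)$, outside which $\Lambda>0$, such that $\E'[\,\cdot\,]=\E[\one_{\cB^c}\Lambda^{-1}\,\cdot\,]$ satisfies
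\[
 \E'[1]\le3^k,\qquad \E'\av{\zz_uX_u}\le D/8,\qquad
 \E'\av{\Theta_u}\le3^k\omega,\qquad \E'\av{\Theta^*_u}\le\omega/8 .
\]
\end{proposition}

\subsection{Proof of the one-step estimates}

\begin{proof}[Proof of Proposition~\ref{prop:onestep}]
\emph{The denominator.} Call a literal \emph{$u$-exceptional} if $1-f_u-w_u<(1-\pi)/2$. Put $\Delta_u=D_u+\omega_u\le9\eta$. By Markov's inequality and Cauchy--Schwarz, a literal is $u$-exceptional with probability at most
\[
 2\,\E\frac{|f_u+w_u-\pi|}{1-\pi}\le10\sqrt{\Delta_u}.
\]
Call a clause $u$-exceptional if at least $m-1$ of its literals are. The expected number of such clauses in $\cA\cup\overline\cA$ is at most
\[
 2dm\cdot100\Delta_u(30\sqrt\eta)^{m-3}\le\tfrac12\,50^{-k}\Delta_u .
\]
Let $\cB$ be the event that the cells having an exceptional clause have total mass above $1/2$. Markov's inequality gives the bound on $\Prb(\cB)$.

Put $h_u=1$ on $u$-exceptional clauses and $h_u=(1-q_u)^{-1}$ on all others, and let $H_u=\prod_\cA h_u\ge1$. Outside $\cB$, Cauchy--Schwarz over the cells without exceptional clauses gives $\av{\widehat U_u}\av{H_u}\ge1/4$. The same holds with bars, so
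\begin{equation}\label{eq:denominator}
 \Lambda^{-1}\le4\min\{\av{H_u},\av{\overline H_u}\}\qquad\text{outside }\cB .
\end{equation}

\emph{Single clauses.} Fix two cells $u,u'$ and let $\psi=\max\{\pi,f_u+4y_u,f_{u'}+4y_{u'}\}$. By~\eqref{eq:H}, $\psi\le4$ and $\E\psi^2\le0.3$. For $1\le j\le m$ put
\[
 P_j=\prod_{i\ne j}\psi(v_i),\qquad Y_j=\sum_{i\ne j}\frac2{1-\pi(v_i)}\ge1 .
\]
Both are independent of $v_j$. With $\xi=(2/3)^k$ and $d\le k2^k$,
\begin{equation}\label{eq:master}
 d\,\E[P_j^2Y_j^3]\le Cdm^3(0.3)^{m-2}\le k^{-3}\xi .
\end{equation}
Each of $p_\pi,p_u,q_{u'}$ is at most $P_j$, and $(1-p_\pi)^{-1}\le Y_j$. A nonexceptional clause has a nonexceptional literal outside position $j$, so $h_{u'}\le Y_j$. It follows that $h_{u'}-1\le P_jY_j$ and $h_{u'}-1\le q_{u'}+P_j^2Y_j$.

Call $W$ a \emph{multiplier of type $(i,i')$}, for $i\in\{0,1\}$ and $i'\in\{0,1,2\}$, if it is the product of $h_{u'}^{\,i}$ and $i'$ factors from $\{1-p_u,1-p_\pi\}$. Then $0\le W\le Y_j$ and $|W-1|\le3P_jY_j$. By~\eqref{eq:H}, each of $d\,\E p_\pi$, $d\,\E p_u$ and $d\,\E q_{u'}$ is within $C\eta\lambda$ of $\lambda$. Bounding the quadratic terms by~\eqref{eq:master} gives
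\begin{equation}\label{eq:mass}
 \E\prod_\cA W=e^{d\,\E(W-1)}\le e^{(i-i'+C\eta)\lambda}.
\end{equation}
Together with~\eqref{eq:denominator}, this proves $\E'[1]\le3^k$. Recall also that weighting by $\prod_\cA W$ and normalizing turns $\cA$ into a Poisson process whose intensity is multiplied by $W$.

\emph{The squared difference.} Let $\mathfrak e(a)$ be $\Lfun(p_u)-\Lfun(p_\pi)$ clipped to $[-1,1]$. Then
\[
 |\mathfrak e|\le\frac{2|p_u-p_\pi|}{1-p_\pi},\qquad
 |\mathfrak e-(p_u-p_\pi)|\le\frac{6|p_u-p_\pi|\max\{p_u,p_\pi\}}{1-p_\pi}.
\]
For the first inequality, distinguish whether $|p_u-p_\pi|\le(1-p_\pi)/2$; for the second, whether $\max\{p_u,p_\pi\}\le1/2$. Moreover, $|p_u-p_\pi|\le\sum_j|f_u-\pi|(v_j)P_j$. Put $\mathfrak m=d\,\E(p_u-p_\pi)$. For every multiplier $W$, \eqref{eq:master} and~\eqref{eq:H} give
\begin{equation}\label{eq:moments}
 d\,\E[W\mathfrak e^2]\le\xi D_u,\qquad
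 |d\,\E[W\mathfrak e]-\mathfrak m|\le\xi\sqrt{D_u},\qquad
 |\mathfrak m|\le Ck\lambda\sqrt{D_u}.
\end{equation}

Write $S=-\ln U$, $\overline S=-\ln\overline U$, $G=U/(U+\overline U)$ and $F=U\overline U/\zz$. Then $\varphi=G-F(1-G)$ and $F\le\min\{U,\overline U\}$. The quantity $G$ is a $\frac14$-Lipschitz function of $S-\overline S$, and $\ln F$ is $1$-Lipschitz in each of $S,\overline S$. Let $V,\overline V$ be the sums of $\mathfrak e$ over $\cA,\overline\cA$. If no clipping occurs, these are the changes in $S,\overline S$ when $\pi$ is replaced by $f_u$. If clipping occurs, then $\sum\mathfrak e^2\ge1\ge X_u$. Hence
\[
 X_u\le\sum_{\cA\cup\overline\cA}\mathfrak e^2+C(V-\overline V)^2
   +C(U_u\overline U_u+U_\pi\overline U_\pi)(V^2+\overline V^2).
\]
Multiply by $U_uH_{u'}$. Each term is then a sum of squares weighted by multipliers on $\cA$ and $\overline\cA$. Under any such weighting, \eqref{eq:moments} shows that $V$ and $\overline V$ are independent, with variances at most $\xi D_u$ and means within $\xi\sqrt{D_u}$ of $\mathfrak m$. Thus $\mathfrak m$ cancels in $V-\overline V$. By~\eqref{eq:mass},
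\[
 \E[U_uH_{u'}X_u]\le Ce^{C\eta\lambda}\big(\xi+k^2\lambda^2e^{-2\lambda}\big)D_u\le D_u/64 .
\]
The last step uses $\lambda\le k\ln2$ for the first summand and $\lambda\ge(1+\varepsilon/2)\ln k$ for the second. The same bound holds for $\E[\overline U_u\overline H_{u'}X_u]$ and for $\E X_u$. Now $\zz_u\le U_u+\overline U_u$ and~\eqref{eq:denominator} give $\E'\av{\zz_uX_u}\le D/8$.

\emph{The terms $\Theta_u$ and $\Theta_u^*$.} We have $g_u\le3\sum_jw_u(v_j)\prod_{i\ne j}(f_u+4y_u)(v_i)$. Therefore $d\,\E g_u\le Ck\lambda\omega_u$ by~\eqref{eq:H}, and $d\,\E[(h_{u'}-1)g_u]\le\xi\omega_u$ by~\eqref{eq:master}. So $z=d\,\E[(h_{u'}+1)g_u]$ satisfies $z\le Ck\lambda\omega_u\le C\eta\lambda$. The Poisson product formula and~\eqref{eq:mass} give
\begin{align*}
 \E[H_{u'}\Theta_u]&=(e^z-1)\,\E H_{u'}\le Ck\lambda e^{(1+C\eta)\lambda}\omega_u\le3^k\omega_u/4,\\
 \E[H_{u'}\Theta^*_u]&=(e^z-1)\,\E[H_{u'}U_u\overline U_u]\le Ck\lambda e^{-(1-C\eta)\lambda}\omega_u\le\omega_u/32 .
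\end{align*}
The remaining claims follow from~\eqref{eq:denominator} and $H_{u'}\ge1$.
\end{proof}

\subsection{Convergence and regularity}

Let $\cK$ be the class of laws of random variables $X\in[0,1)$ with
\[
 |\E X-\tfrac12|\le\delta,\qquad \E(X-\tfrac12)^2\le\eta,\qquad \E(1-X)^{-3}\le10 .
\]
It is weakly compact and contains $\delta_{1/2}$.

\begin{proof}[Proof of Proposition~\ref{prop:sp}]
We first check that $T_r\cK\subseteq\cK$, using the notation of the preceding proof with $\pi\sim x\in\cK$. By symmetry, $\E\varphi=(1-\E F)/2$, and $\E F\le\E U\le e^{-(1-C\eta)\lambda}\le\delta$. Next, $|\varphi-1/2|\le|S-\overline S|/4+F$, and $\E(S-\overline S)^2=2d\,\E\Lfun(p_\pi)^2\le\xi$ by~\eqref{eq:master}. Finally, $(1-\varphi)^{-1}\le1+U/\overline U$, and
\[
 \E(U/\overline U)^3\le\exp\big(9d\,\E[p_\pi^2(1-p_\pi)^{-3}]\big)\le e^\xi .
\]
These estimates give the three defining inequalities.

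Given two laws in $\cK$, apply Proposition~\ref{prop:onestep} with one cell, $y_u=0$, and $(\pi,f_u)$ an optimal coupling. The bound $\E X_u\le D_u/8$ says that $T_r$ contracts the quadratic Wasserstein distance. Hence $T_r$ has a unique fixed point $x_r\in\cK$, and the iteration converges to it.

For the derivative we follow the envelope argument of~\cite[\S3]{AV1}. The inverse moment bound makes the logarithms in~\eqref{eq:complexity} and~\ref{F3} uniformly integrable, so $\Sigma_r(x)$ and $\partial_r\Sigma_r(x)$ are continuous on $I_k\times\cK$. By~\ref{F3}, every minimizer of $\Sigma_r$ on $\cK$ is a fixed point. Thus $x_r$ is the unique minimizer, and it is continuous in $r$ by compactness. The increment $\Sigma(r')-\Sigma(r)$ lies between the increments of $\Sigma_\cdot(x_{r'})$ and $\Sigma_\cdot(x_r)$. Dividing by $r'-r$ gives $\Sigma'(r)=\partial_r\Sigma_r(x_r)$, and~\ref{F3} evaluates this.
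\end{proof}

Let $\chi(r)=\E\ln\zz(U,\overline U)$ for the input law $x_r$. Proposition~\ref{prop:sp} gives $\chi(r)=\Sigma(r)+(k-1)r\Sigma'(r)$, or equivalently
\begin{equation}\label{eq:ode}
 \frac{d}{ds}\big[s\,\Sigma(r(s))\big]=\chi(r(s)).
\end{equation}

\section{Adding one variable}\label{sec:step}

\subsection{Weighted blocks}

A free variable of a block is \emph{$R$-tame} if its residual component is a tree with at most $R$ variables. Otherwise it is \emph{$R$-wild}. Let $\wild_R(\gamma)$ be the number of $R$-wild variables.

A \emph{state} of $\Phi_n$ is a pair $(E,\gamma)$ with $|E|\le\rho$ and $\gamma$ a block of $\Phi_n-E$. We give it the weight
\begin{equation}\label{eq:weight}
 \zeta^{|E|}\cdot\min\{4^{\beta(\gamma)},e^{bN}\}\cdot\exp\big(\kappa_N\wild_{R_N}(\gamma)\big).
\end{equation}
Here $b\in[0,2\delta]$ is constant, $\kappa_N\ge0$, $R_N\ge1$ and $\kappa_NR_N\to0$. Each application will use at most one of the three factors. Let $\cZ_n\ge Z_n$ be the total weight and $\mu_n$ the resulting probability measure on states. For $\theta>0$, let $\cG_n(\theta)$ be the event
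\[
 \ln\cZ_n\ge(b+2\zeta+\theta)N .
\]

The \emph{$R$-label} of a variable records whether it is deleted, frozen to $0$, frozen to $1$, $R$-wild or $R$-tame, and in the last case the number of variables in its component. The \emph{$(L,R)$-cells} are the classes of states with given $R$-labels on the variables $1,\ldots,L$, which we call \emph{pins}. The cells have masses given by $\mu_n$. For a cell $u$ and a literal $l$, let $f_u(l),y_u(l),w_u(l)$ be the conditional probabilities that $l$ is frozen to false, free, and $R$-wild. Put
\[
 D^{(t)}_n(L,R)=\Big\langle\frac1{2n}\sum_l\big(f_u(l)-\pi_l^{(t)}\big)^2\Big\rangle,
 \qquad \omega_n(R)=\Big\langle\frac1{2n}\sum_lw_u(l)\Big\rangle .
\]
The first quantity is nondecreasing in $L$ and $R$ by convexity. The second does not depend on $L$ and is nonincreasing in $R$.

Fix a time $s$. For bounded nonnegative random variables $X_n$, let $[X_n]$ be the supremum of $\limsup_N\E[X_n\one_{\cG_n(\theta)}]$ over all $\theta>0$ and all sequences $n=n(N)$ with $n/N\to s$. Define
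\[
 \sD_t=\sup_{L,R}\,[D_n^{(t)}(L,R)],\qquad \sw=\lim_{R\to\infty}[\omega_n(R)].
\]

\begin{proposition}[Comparison with SP]\label{prop:comparison}
At every time $s$, we have $\sD_t\le4^{-t}+4^k\zeta$ for all $t\ge0$, and $\sw\le\zeta$.
\end{proposition}

\begin{corollary}[Increments]\label{cor:increments}
Let $b=\kappa_N=0$, $\theta>0$ and $n/N\to s$. Put $A=\cZ_{n+1}/\cZ_n$, and let $\zz=\zz(U,\overline U)$ be computed from the input law $x_{r(s)}$.
\begin{enumerate}[label=(\alph*)]
\item If $\zeta=0$ and $g$ is bounded and Lipschitz, then $\one_{\cG_n(\theta)}\big(\E[g(A)\mid\Phi_n]-\E g(\zz)\big)\to0$ in probability.
\item If $\zeta>0$, then $A\ge\zeta/2$ on $\cG_n(\theta)$, and $\liminf_N\E[\one_{\cG_n(\theta)}\ln A]\ge\chi(r(s))-C_k\zeta^{1/4}$.
\end{enumerate}
\end{corollary}

\subsection{Proofs of the comparison results}\label{sec:comparison-proof}

Fix $t$ and $R$. Tame and wild refer to this $R$ unless stated otherwise.

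\subsubsection{Checking the hypotheses}\label{sec:hypotheses}

The last two factors in~\eqref{eq:weight} have product at most $e^{2\rho+o(N)}$. By Lemma~\ref{lem:geometry}, the states that contain no good configuration have total weight at most $e^{-14\rho}\max\{\cZ_n,1\}$ w.h.p. Every other state $(E,\gamma)$ has at most two \emph{descendants} among the states of $\Phi_{n+1}$. One is its extension, if that is nonempty. The other, when $\zeta>0$, is $(E\cup\{n+1\},\gamma)$. A state of $\Phi_{n+1}$ that is not such a descendant contains only configurations with bad restrictions, so these states obey the same bound. We may ignore both exceptional classes. Since w.h.p.\ one step multiplies weights by at most $e^{o(N)}$ (see~\eqref{eq:upper-ratio} below), $\cG_{n+1}(\theta)$ implies $\cG_n(\theta/2)$ outside an event of probability $o(1)$.

Now work on $\cG_n(\theta/2)$, and choose one configuration in each state. For each $E$, at most one chosen configuration is within distance $\rho/2$ of a given point. The corresponding states have total weight at most $(1+\zeta)^ne^{bN+o(N)}$, an exponentially small fraction of $\cZ_n$. With Lemma~\ref{lem:geometry}(ii) and (iii), this shows that two independent samples from $\mu_n$ are at distance at least $(1/2-\eta)n$, except with exponentially small probability. The same is then true inside every cell of mass at least $1/N$, and we ignore the lighter cells.

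Two states at that distance freeze at least $(1/2-\eta-8\delta)n$ variables to opposite values. So the average of $2f_u(v)f_u(\neg v)$ over the variables is at least $1/2-\eta-8\delta-o(1)$. For $f,f'\ge0$ with $f+f'\le1$,
\[
 (f-\tfrac12)^2+(f'-\tfrac12)^2\le\tfrac12-2ff'.
\]
This gives the second condition of~\eqref{eq:H} for $f_u$ and a uniform literal. The first and third hold because every state has at most $2\delta n$ free and at most $2\delta n$ deleted variables.

We take $\pi=\pi^{(t)}$. This is a function of a neighborhood of bounded depth. The empirical law of these neighborhoods converges in probability to the law of the Poisson tree, where $\pi$ has law $T^t_{r(s)}\delta_{1/2}\in\cK$. Discard the variables whose neighborhood is not a tree of size below a bound that grows sufficiently slowly. Only $o(N)$ variables are discarded, and w.h.p.\ none of them shares a clause with $n+1$. On the remaining literals, the moments of $\pi$ in~\eqref{eq:H} converge to their values on the tree. Thus all of~\eqref{eq:H} holds w.h.p.

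\subsubsection{Pinning}\label{sec:pinning}

We recall the short proof of the pinning lemma~\cite{Mon,RT,CKPZ}. Let $\mathsf h(L)$ be the expectation, restricted to $\cG_n(\theta/2)$, of the conditional entropy under $\mu_n$ of the label of variable $L+1$ given the $(L,R)$-cell. By exchangeability, $\mathsf h$ is nonincreasing, and $0\le\mathsf h\le\ln(R+4)$. Given the cell, compare the joint law of the labels of $j$ further variables with the product of its marginals. Their expected relative entropy is
\[
 \sum_{i<j}\big(\mathsf h(L)-\mathsf h(L+i)\big)\le j\big(\mathsf h(L)-\mathsf h(L+j)\big).
\]
By Pinsker's inequality, for all $L_0,j$ and $\alpha>0$ there is a bounded sequence $L=L(N)\ge L_0$ for which their expected total variation distance is at most $\alpha$.

The neighbors of $n+1$ are uniformly random, independent of $\Phi_n$, and bounded in number in probability. We may therefore treat their labels as independent in each cell. Below, $o_*(1)$ denotes an error that tends to zero in probability when first $N\to\infty$, then $\alpha\to0$, and then $j\to\infty$.

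\subsubsection{The descendants of a state}\label{sec:descendants}

Let $l$ be a literal on $n+1$. Let $\cA$ and $\overline\cA$ be the new clauses containing $l$ and $\neg l$, each recorded by its $m$ old literals. Up to $o(1)$ in total variation, they are distributed as in Section~\ref{sec:mixtures}. W.h.p.\ their variables are farther than any fixed distance in $\Phi_n$ from each other and from the pins. In particular, the tame ones lie in distinct residual components, and $\pi_l^{(t+1)}=\varphi(U_\pi,\overline U_\pi)$.

Fix an old state. A new clause is \emph{active} if each of its old literals is free or frozen to false. It is a \emph{warning} if all of them are frozen to false. Let $K$ be the number of occurrences of wild variables in active clauses. For independent labels in the cell $u$,
\begin{equation}\label{eq:touch}
 \E_u[4^K-1]=\Theta_u,\qquad \E_u[(4^K-1)\one\{\text{no warning}\}]=\Theta_u^* .
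\end{equation}
We record three properties of the extension.

First, the new residual graph is contained in the old one together with $n+1$ and the active clauses. Attaching distinct tame components creates no cycle, and each wild occurrence raises the cyclomatic number by at most one. Also, $\wild_{R_N}$ grows by at most $1+kR_N|\cA\cup\overline\cA|$. Hence
\begin{equation}\label{eq:upper-ratio}
 \text{the weight is multiplied by at most }(1+o(1))\,4^K .
\end{equation}

Second, suppose that no clause of $\cA$ consists only of literals that are wild or frozen to false. We can then set $l$ to false and satisfy every active clause of $\cA$ by a tame variable, whatever values the wild variables take. The extension is nonempty and its residual graph contains all the old wild components. So $\beta$ does not decrease, $\wild_{R_N}$ decreases by at most $kR|\cA\cup\overline\cA|$, and the weight is multiplied by at least $1-o(1)$. The same holds for $\overline\cA$. Therefore
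\begin{equation}\label{eq:lower-ratio}
 A=\cZ_{n+1}/\cZ_n\ge\Lambda-o_*(1).
\end{equation}

Third, suppose that $K=0$. Then $l$ can be false exactly when $\cA$ has no warning, and true exactly when $\overline\cA$ has no warning. We call this the \emph{warning rule}. If the extension is nonempty, its weight is $1+o(1)$ times the old weight, and the labels of the pins are unchanged. If $n+1$ is free, its component is a tree with at most $1+kR|\cA\cup\overline\cA|$ variables.

\subsubsection{The recursion}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
By exchangeability and sign symmetry, the expected averages over literals in $\Phi_{n+1}$ may be computed at $l$. The quantities to be bounded are at most one, so the event $\cB$ of Proposition~\ref{prop:onestep} contributes at most its probability. Outside $\cB$, the bound $\E'[1]\le3^k$ shows that dividing an error $o_*(1)$ by $\Lambda$ leaves an error $o_*(1)$.

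\emph{Wild variables.} If $n+1$ is free, there is no warning. By~\eqref{eq:touch} and~\eqref{eq:upper-ratio}, the extensions with $K\ge1$ in which $n+1$ is free have total weight at most $(\frac43\av{\Theta^*_u}+o_*(1))\cZ_n$. When $K=0$, the variable $n+1$ is not $R'$-wild unless $1+kR|\cA\cup\overline\cA|>R'$. Use~\eqref{eq:lower-ratio} and Proposition~\ref{prop:onestep}, let $R'\to\infty$, and then let $R\to\infty$. This gives $\sw\le50^{-k}(\sD_t+\sw)+\sw/6$, so
\begin{equation}\label{eq:w}
 \sw\le2\cdot50^{-k}\,\sD_t .
\end{equation}

\emph{Marginals.} For a finite measure $M$ on pairs $(u,i)$ with $i\in\{0,1\}$, write $M(u)=M(u,0)+M(u,1)$ and
\[
 \Psi(M)=\sum_uM(u)\Big(\frac{M(u,1)}{M(u)}-\pi_l^{(t+1)}\Big)^2 .
\]
The partial derivatives of $\Psi$ are at most $3$ in absolute value. Let $M$ record the weights of the new states, divided by $\cZ_n$, according to their cell and the indicator that $l$ is frozen to false. The contribution of $l$ to $D^{(t+1)}_{n+1}(L,R)$ is $\Psi(M)/A$.

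Let $M_0$ be the measure obtained by applying the warning rule to all old states, with independent labels in each cell. Its total mass is $\av{\zz_u}$, and $\Psi(M_0)=\av{\zz_uX_u}$. Apart from errors $o_*(1)$, the two measures differ only through the deletion of $n+1$ and through old states with $K\ge1$. Since $4^K+1\le2(4^K-1)$ for these,
\begin{equation}\label{eq:tv}
 \|M-M_0\|_1\le\zeta+2\av{\Theta_u}+o_*(1).
\end{equation}
Apply~\eqref{eq:lower-ratio} and Proposition~\ref{prop:onestep}. As $L_0$ and $R$ can be arbitrarily large,
\[
 \sD_{t+1}\le50^{-k}(\sD_t+\sw)+\sD_t/8+3^{k+1}(\zeta+2\sw).
\]
By~\eqref{eq:w}, $\sD_{t+1}\le\sD_t/4+3^{k+1}\zeta$. Since $\sD_0\le1$, the bound on $\sD_t$ follows. Letting $t\to\infty$ in~\eqref{eq:w} gives $\sw\le\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:increments}]
Put $\zz_\pi=\zz(U_\pi,\overline U_\pi)$. Changing one input at a time gives $\E|\zz_u-\zz_\pi|\le2dm\sqrt{D_u}$. With~\eqref{eq:tv} and the two propositions, this yields
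\[
 \limsup_N\E\big[\one_{\cG_n(\theta)}\min\{1,|A-\zz_\pi|\}\big]\le C_k(2^{-t}+\sqrt\zeta).
\]
The conditional law of $\zz_\pi$ given $\Phi_n$ converges in probability to its law on the tree, which converges to the law of $\zz$ as $t\to\infty$. This proves (a).

For (b), every state with $|E|<\rho$ gives a state of $\Phi_{n+1}$ by deleting $n+1$. The other states have total weight at most $3^n\zeta^\rho\le1/2$. Hence $A\ge\zeta/2$. With $y=\zeta^{1/4}$,
\[
 \ln A\ge\ln\max\{y,\min\{A,1\}\}-\min\{\ln(2/\zeta),\,y/A\}.
\]
The first term is nonpositive and $y^{-1}$-Lipschitz in $A$, so its limiting expectation on $\cG_n(\theta)$ is at least $\chi(r(s))-C_k\sqrt\zeta/y$. By~\eqref{eq:lower-ratio}, the limiting expectation of the subtracted term is at most $\zeta\ln(2/\zeta)$ on $\cB$ and at most $3^ky$ outside $\cB$.
\end{proof}

\section{The number of blocks}\label{sec:blocks}

\begin{proposition}[Counting blocks]\label{prop:blocks}
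If $s_0$ is a subcritical time and $n_0/N\to s_0$, then $N^{-1}\ln Z_{n_0}\to s_0\Sigma(r(s_0))$ in probability.
\end{proposition}
\begin{proof}
Take $b=\kappa_N=0$.

\emph{Lower bound.} Let $\zeta=0$, so that $\cZ_n=Z_n$. If $n/N$ tends to a subcritical time, then $\cG_n(\theta)$ holds w.h.p.\ for some $\theta>0$. When $Q_n\ge e^{4\rho}$, this is Lemma~\ref{lem:geometry}(iii). Otherwise w.h.p.\ $B_n=0$, so all solutions lie in blocks. For small $\tau>0$ the formula $\Phi_{n+\lfloor\tau N\rfloor}$ is satisfiable w.h.p., and Lemma~\ref{lem:extension} then forces $Z_n\ge(3/2)^{\tau N/2}$ w.h.p.

Choose a subcritical $s_1>s_0$ and put $n_1=\lfloor s_1N\rfloor$. By~\ref{F1} and Lemma~\ref{lem:geometry}, w.h.p.\ all $n\le n_1$ satisfy $Z_n\ge1$ and
\[
 Z_{n+1}\le Z_n+2B_n\le(1+2e^{-17\rho})Z_n .
\]
For $0<y<1$ put $g_y(A)=\ln\max\{y,\min\{A,1\}\}$. Then w.h.p.
\[
 0\le\ln Z_{n_1}\le\ln Z_{n_0}+\sum_{n_0\le n<n_1}g_y(Z_{n+1}/Z_n)+o(1).
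\]
The summands are bounded; we set them to zero when $Z_n=0$. Thus their sum differs from the sum of their conditional expectations by $o(N)$ w.h.p. Apply Corollary~\ref{cor:increments}(a) and bounded convergence, and let $y\to0$. By~\eqref{eq:ode}, w.h.p.
\[
 N^{-1}\ln Z_{n_0}\ge-\int_{s_0}^{s_1}\chi(r(s))\,ds-o(1)=s_0\Sigma(r(s_0))-s_1\Sigma(r(s_1))-o(1).
\]
Now let $r(s_1)\uparrow\rsat$ and use $\Sigma(\rsat)=0$.

\emph{Upper bound.} Choose instead a time $s_1$ with $r(s_1)>\rsat$, and let $\zeta>0$. By~\ref{F2} and~\eqref{eq:degrees}, there is $c>0$ such that w.h.p.\ $\Phi_{n_1}-E$ is unsatisfiable whenever $|E|\le cN$. For small $\zeta$, therefore, $\cZ_{n_1}\le3^{n_1}\zeta^{cN}\le1$ w.h.p.

Put $J_n=\max\{\ln\cZ_n,3\zeta N\}$, so that $\E J_{n_1}=3\zeta N+o(N)$. The increment $J_{n+1}-J_n$ is at least $\ln(\cZ_{n+1}/\cZ_n)$ on $\cG_n(\zeta)$, and it is nonnegative otherwise. Corollary~\ref{cor:increments}(b), Fatou's lemma and~\eqref{eq:ode} give
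\[
 \limsup_N N^{-1}\E J_{n_0}\le s_0\Sigma(r(s_0))-s_1\Sigma(r(s_1))+C_k\zeta^{1/4}.
\]
Let $\zeta\to0$ and then $r(s_1)\downarrow\rsat$. The nonnegative variable $N^{-1}\ln\max\{Z_{n_0},1\}$ has limiting mean at most $s_0\Sigma(r(s_0))$. With the lower bound, this proves convergence in probability.
\end{proof}

\section{From blocks to clusters}\label{sec:clusters}

From now on $\zeta=0$. Fix a compact interval $\mathcal T$ of subcritical times with $1$ in its interior. Suppose that $n/N\to1$ and $n_0=n-\lfloor\tau N\rfloor$, where $\tau>0$ is small. Proposition~\ref{prop:blocks} shows that w.h.p.
\begin{equation}\label{eq:back}
 Z_{n_0}\le e^{C_k\tau N}Z_n .
\end{equation}

\subsection{Counting clusters}

\begin{lemma}[Residual cycles]\label{lem:cycles}
If $n/N\to1$, then w.h.p.\ $\sum_\gamma\min\{4^{\beta(\gamma)},4^\rho\}\le e^{o(N)}Z_n$, where the sum is over the blocks of $\Phi_n$.
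\end{lemma}
\begin{proof}
Use the weights~\eqref{eq:weight} at $n_0$, with $\kappa_N=0$ and a fixed $b\in[0,2\delta]$. The cyclomatic number is at most the total degree of the $R$-wild variables. Since $\sw=0$, \eqref{eq:degrees} shows the following for all $c,\theta>0$: w.h.p., if $\cG_{n_0}(\theta)$ holds, then at least half of the weight is on blocks with $\beta\le cN$. In that case $\cZ_{n_0}\le2\cdot4^{cN}Z_{n_0}$. Hence w.h.p.\ $\cZ_{n_0}\le e^{o(N)}\max\{e^{bN},Z_{n_0}\}$.

For each $b\in\tau\mathbb Z\cap[0,2\delta]$, form the class of blocks of $\Phi_{n_0}$ with $\min\{4^\beta,4^\rho\}\in[e^{bN},e^{(b+\tau)N})$. By the preceding bound, it has at most
\[
 e^{o(N)}\max\{1,\,e^{-bN}Z_{n_0}\}
\]
members. If the maximum is $1$, then by Lemma~\ref{lem:extension} all their extensions to $n$ are empty, except with exponentially small probability. Otherwise we use that there are at most $C_k\tau N$ new clauses, again with an exponentially unlikely exception. Extension then raises $\beta$ by at most $C_k\tau N$, so the class contributes at most $e^{C_k\tau N}Z_{n_0}$ to the sum. The blocks of $\Phi_n$ that are not extensions contribute at most $4^\rho2^{\tau N}B_{n_0}\le Z_{n_0}$. Thus w.h.p.
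\begin{equation}\label{eq:cycles}
 \sum_\gamma\min\{4^{\beta(\gamma)},4^\rho\}\le e^{C_k\tau N}Z_{n_0}.
\end{equation}
Apply~\eqref{eq:back} and let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Every block is a union of $\ell$-clusters, and an $\ell$-cluster outside the blocks consists of bad solutions. By Lemma~\ref{lem:forest},
\[
 Z_N\le\mathcal N_\ell\le\sum_\gamma\min\{2^{\beta(\gamma)},2^\rho\}+B_N .
\]
Lemmas~\ref{lem:geometry} and~\ref{lem:cycles} and Proposition~\ref{prop:blocks} prove the first assertion.

Now condition on $\Phi_N$ having exactly $\lfloor rN\rfloor$ clauses. This event has probability of order $N^{-1/2}$, so exponentially unlikely events remain unlikely. For fixed $\tau$, its conditional probability given $\Phi_{n_0}$ is $O(N^{-1/2})$, so properties that $\Phi_{n_0}$ has w.h.p.\ also persist. Hence~\eqref{eq:cycles}, the estimate for $Z_{n_0}$, and $B_N\le e^{-20\rho}Q_{n_0}\le Z_{n_0}$ remain valid w.h.p. This gives the upper bound.

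For the lower bound, add clauses to obtain w.h.p.\ a copy of $\PHI_k(N,r+\tau)$. W.h.p.\ it has $\exp(N\Sigma(r+\tau)+o(N))$ blocks, and for small $\tau$ their number is at least $e^{-4\rho}Q_N$ by Lemma~\ref{lem:geometry}(iii). Pick one solution from each. These solutions are at mutual distance more than $\rho$, and all but $e^{-20\rho}Q_N$ of them are good for the original formula. The good ones lie in distinct blocks of that formula. Let $\tau\to0$.
\end{proof}

\subsection{Rare families of blocks}

Let $\nu_n$ be the measure on the blocks of $\Phi_n$ that weights each block by its number of $\ell$-clusters. Lemmas~\ref{lem:forest} and~\ref{lem:cycles} and Cauchy--Schwarz show that w.h.p.\ every family $\mathcal F$ of blocks satisfies
\begin{equation}\label{eq:rare}
 \nu_n(\mathcal F)\le e^{o(N)}\sqrt{|\mathcal F|/Z_n}.
\end{equation}
So a family that is exponentially rare among blocks is negligible under $\nu_n$. We apply this to the blocks at which the warning rule could fail.

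\begin{lemma}[Blocks with many wild variables]\label{lem:wild}
For every $\alpha>0$ there are $R$ and $c>0$ with the following property. For all large $N$ and all $n$ with $n/N\in\mathcal T$, with probability at least $1-\alpha$, at most $e^{-cN}Z_n$ blocks of $\Phi_n$ have $\wild_R\ge\alpha N$.
\end{lemma}
\begin{proof}
Suppose not. Then there are $N_j$ and $n_j$, with $N_j/j^3\to\infty$, for which the assertion fails with $R=j$ and $c=j^{-3}$. We may assume that $n_j/N_j$ converges. Along this sequence use~\eqref{eq:weight} with $b=0$, $R_N=j$ and $\kappa_N=j^{-2}$. The blocks with $\wild_j<\alpha N/2$ have total weight at most $e^{\kappa_N\alpha N/2}Z_n$. With probability more than $\alpha$, the others have total weight at least $e^{(\kappa_N\alpha-j^{-3})N}Z_n$, which is larger when $j$ is large. On that event, $\omega_n(R)\ge\alpha/8$ for every $R\le j$. Since $\cG_n(\theta)$ holds w.h.p.\ for small $\theta$, this contradicts $\sw=0$.
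\end{proof}

Call a variable $v$ \emph{$R$-regular} for a block of $\Phi_n$ if the restriction of that block lies in a block of $\Phi_n-\{v\}$ in which no neighbor of $v$ is $R$-wild.

\begin{lemma}[Most variables are regular]\label{lem:regular}
If $n/N\to1$, then
\[
 \lim_{R\to\infty}\limsup_N\ \E\,\nu_n(\text{variable $n$ is not $R$-regular})=0 .
\]
\end{lemma}
\begin{proof}
Fix $y>0$. Choose $\alpha$ small in terms of $y$, take $R,c$ from Lemma~\ref{lem:wild}, and then choose $\tau$ small. Let $V=\{n_0+1,\ldots,n\}$, and call a clause new if it meets $V$. We discard three families of blocks of $\Phi_n$.

The first consists of the blocks that do not extend a block of $\Phi_{n_0}$ containing a good solution. It has at most $2^{\tau N}B_{n_0}$ members. The second consists of the extensions of blocks with $\wild_R\ge\alpha N$. With probability at least $1-\alpha$, it has at most $e^{-cN}Z_{n_0}$ members. The third consists of the remaining extensions for which more than $y|V|/k$ new clauses contain an $R$-wild variable of the original block. Given $\Phi_{n_0}$ and that block, the number of such clauses is Poisson with mean at most $C_k\alpha|V|$. So the conditional expected size of the third family is at most
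\[
 Z_{n_0}\,(C_k\alpha/y)^{y|V|/k}.
\]
By~\eqref{eq:back} and the order in which $\alpha$ and $\tau$ were chosen, all three families are exponentially small fractions of $Z_n$ with probability at least $1-\alpha-o(1)$. By~\eqref{eq:rare}, they are then negligible under $\nu_n$.

For any other block, at most $y|V|$ variables of $V$ share a clause with an $R$-wild variable of the original block. Let $v\in V$ be none of these, and suppose that no other variable of $V$ is joined to $v$ by a path of at most $R+1$ clauses. By Lemma~\ref{lem:extension}, the original block extends to a block of $\Phi_n-\{v\}$. The residual components of the neighbors of $v$ meet no new clause of that formula, so they are unchanged. Thus $v$ is $R$-regular. The expected fraction of $V$ violating the condition on paths is $O(\tau)$ for fixed $k$ and $R$. By exchangeability, the limit superior in the statement is at most $y+\alpha+O(\tau)$ for this $R$, and hence for all larger $R$.
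\end{proof}

\subsection{Completion of the marginal theorem}

\begin{proof}[Proof of Theorem~\ref{thm:marginals}]
We repeat Section~\ref{sec:comparison-proof} at time $s=1$, with $\nu_n$ in place of $\mu_n$ and the event $Z_n\ge1$ in place of $\cG_n(\theta)$.

The weights now lie in $[1,2^\rho]$, and by~\eqref{eq:rare} each single block has exponentially small mass. These are the properties of the weights needed to verify~\eqref{eq:H} in Section~\ref{sec:hypotheses}. Pinning is unchanged. Lemma~\ref{lem:wild} and~\eqref{eq:rare} give $\sw=0$.

Consider an old block with $K=0$ and a nonempty extension. The block and its extension are both products of the same solution set on the wild variables with the solution set of an acyclic formula. The latter factor is connected by Lemma~\ref{lem:forest}. So the two have the same number of $\ell$-clusters, and the warning rule holds with weight ratio exactly one.

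It remains to replace~\eqref{eq:upper-ratio} and~\eqref{eq:lower-ratio}. The old blocks with $K\ge1$ have expected $\nu_n$-mass at most $C_k\E\omega_n(R)$, which vanishes as $R\to\infty$. By Lemma~\ref{lem:regular}, so does the expected $\nu_{n+1}$-mass of the new blocks that do not extend a block with $K=0$. Outside $\cB$ we have $\av{\zz_u}\ge\Lambda$, and $\E'[1]\le3^k$. Hence, outside $\cB$, the normalized measures $M/A$ and $M_0/\av{\zz_u}$ differ by an error that vanishes in probability under the limits defining $o_*(1)$, followed by $R\to\infty$. Proposition~\ref{prop:onestep} gives $\sD_{t+1}\le50^{-k}\sD_t+\sD_t/8$, and therefore $\sD_t\le4^{-t}$.

Finally, take $j$ variables that are not pins. By Section~\ref{sec:pinning}, their projections are independent in each cell, up to an arbitrarily small expected error. In the cell $u$, the law of the projection of $v$ is within total variation distance
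\[
 |f_u(v)-\pi_v^{(t)}|+|f_u(\neg v)-\pi_{\neg v}^{(t)}|
\]
of $\mathsf P_v^{(t)}$. The expectation of this bound is at most $2\sqrt{\sD_t}+o(1)\le2^{1-t}+o(1)$. By exchangeability, this proves the theorem for the projection of a block drawn from $\nu_N$.

A uniformly random $\ell$-cluster lies in a block w.h.p., by Lemma~\ref{lem:geometry}(iii), and that block has law $\nu_N$. Variables frozen in the block are frozen in the cluster. Tame variables of the block are free in the cluster by Lemma~\ref{lem:forest}. So the two projections can differ only at wild variables, and these have vanishing probability because $\sw=0$.
\end{proof}

\end{document}
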